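\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\La}{\Lambda}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\dd}{\,{\rm d}}

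\title[Pointwise local equilibrium and a Liouville theorem]{Pointwise local equilibrium and a Liouville theorem for lattice gases in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study exclusion processes with speed change that are reversible for the Bernoulli measures, in any dimension $d$, without gradient condition, attractiveness or duality. Let such a process run for a time $R^2$ in a box of size $R$, with arbitrary initial data and an arbitrary mechanism at the boundary. We prove that its law in the central box of size $R^{2/(d+2)-\varepsilon}$ is then polynomially close in total variation to a mixture of Bernoulli measures. No average is taken in space or time, and the exponent $2/(d+2)$ is optimal. It follows that every stationary measure on $\Z^d$ is a mixture of Bernoulli measures, that the process converges to equilibrium from every configuration having a density, and that local equilibrium holds at every site in the hydrodynamic limit. The proof iterates a local consistency-stability estimate over scales.
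\end{abstract}

\maketitle
\tableofcontents

\section{The general method}

The hydrodynamic description of a lattice gas rests on local equilibrium: after a long time, the gas around any point should be close to an equilibrium state. The entropy methods \cite{GPV88,Yau91,Var93,FUY96} prove this after averaging over the point. Their quantitative versions \cite{DMOW18,FGW24}, and the consistency-stability method of \cite{MM22,MMM24}, control the empirical measure or an error per unit volume, and do not see a prescribed site either. The sharper entropy bounds of \cite{JM18,LS26} concern gradient models with well-prepared data. At a prescribed site, the classical tools are duality \cite[Chapter~VIII]{Lig85} and attractiveness \cite{Lan93}, \cite[Chapter~9]{KL99}.

The same difficulty appears in the long-time behaviour on $\Z^d$, and first in the problem of finding all stationary measures of Spitzer's exclusion process with speed change \cite{Spi70}. For constant rates this was solved by Liggett and Spitzer using duality, see \cite[Chapter~VIII]{Lig85}. For general rates the translation-invariant stationary measures are known \cite{Geo79}. The entropy argument of Holley and Stroock \cite{HS77}, which dispenses with translation invariance for reversible spin systems, is confined to $d\le2$. To our knowledge the problem was open in $d\ge3$.

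We solve both problems for all non-degenerate local rates that are reversible for the Bernoulli measures, by proving an interior regularity estimate for the law of the process. Interacting Gibbs measures, and the unbounded spins of \cite{MM22}, are not treated.

The division into microscopic stability, macroscopic stability and consistency is taken from Menegaki and Mouhot \cite{MM22}. Their microscopic stability is a Wasserstein contraction, which is not available here, and we replace it by a localised entropy estimate. Local entropy production bounds go back to \cite{HS77,Fri90}. Ours has no error of the order of the volume, like the $L^2$ estimates of \cite{JLQY99,GGM22,FGW24}, and it survives conditioning on the future. The iteration over scales is the scheme of large-scale regularity in homogenization \cite{AL87,AS16}, applied to convex interface models in \cite{AD24}. The splitting of the entropy into two scales is as in \cite{GOVW09}. Consistency relies on the quantitative homogenization theorem of Funaki, Gu and Wang \cite{FGW24}.

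\subsection{Set up and notation}

Configurations are denoted by $\eta\in\{0,1\}^{\Z^d}$ and translations by $\tau_z$. We set $\La_r:=[-r,r]^d\cap\Z^d$ and $\bar\eta_B:=|B|^{-1}\sum_{x\in B}\eta_x$. For a nearest-neighbour bond $b$, the configuration $\eta^b$ is obtained by exchanging the two occupation numbers in $b$. The generator is
\[
\cL\Phi:=\sum_b c_b\nabla_b\Phi,\qquad \nabla_b\Phi(\eta):=\Phi(\eta^b)-\Phi(\eta).
\]
Our only assumption is the following.

\smallskip\noindent
\textbf{(HSC)} There are $\bar c\ge1$ and an integer $r_0\ge1$ such that $1\le c_b\le\bar c$, $c_{b+z}=\tau_zc_b$, and $c_b$ depends only on the sites outside $b$ that lie within sup-distance $r_0$ of both ends of $b$.
\smallskip

The Bernoulli product measures $\nu_\rho$, $\rho\in[0,1]$, are then reversible. We write $\chi(\rho):=\rho(1-\rho)$.

A \emph{local solution} in $\La_R$ is a c\`adl\`ag process $(\eta(t))_{0\le t\le t_*}$ in $\{0,1\}^{\La_R}$, adapted to a filtration $(\cF_t)$, such that $\Phi(\eta(t))-\int_0^t\cL\Phi(\eta(s))\dd s$ is a martingale for every $\Phi$ depending only on $\La_{R-r_0}$. Nothing is required of the initial law or of the remaining sites.

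For a probability measure $\mu$ with marginal $\mu_\La$ on $\La$, define
\[
H_\La(\mu|\rho):=H(\mu_\La|\nu_\rho),\qquad
\cD^b_\La(\mu):=\sum_\xi\Big(\sqrt{\mu_\La(\xi^b)}-\sqrt{\mu_\La(\xi)}\Big)^2,\qquad
\cD_\La:=\sum_{b\subset\La}\cD_\La^b,
\]
where $H$ is the relative entropy. All three increase with $\La$. Since $\nu_\rho$ is a product, $\La\mapsto H_\La$ is supermodular, and in particular superadditive. If $J$ depends on $\La$ and $J(\eta^b)=-J(\eta)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:anti}
\mu(J)^2\le\cD^b_\La(\mu)\,\mu(J^2).
\end{equation}
The Hellinger distance is $\sd(\mu,\mu'):=\|\sqrt\mu-\sqrt{\mu'}\|_{\ell^2}$. Its square is jointly convex, and $\|\mu-\mu'\|_\TV^2\le\sd(\mu,\mu')^2\le H(\mu|\mu')$. We identify $u\in[0,1]$ with the Bernoulli law of mean $u$, and call $\rho$ \emph{admissible} if $R^{-d}\le\rho\le1-R^{-d}$. Then
\begin{equation}\label{eq:hell}
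\sd(u,v)^2\le\min\Big\{2|u-v|,\frac{(u-v)^2}{\chi(v)}\Big\},\qquad
H(u|\rho)\le C\,\sd(u,\rho)^2\log R\quad\text{for admissible }\rho.
\end{equation}
The second bound follows from $x\log x-x+1\le C(1+\log_+x)(\sqrt x-1)^2$.

Let $A$ be an event of positive probability, which may depend on the whole trajectory. Its \emph{cost} is $\cC(A):=-\log\PP(A)$, and $\mu^A_t$ is the law of $\eta(t)$ given $A$. By the martingale property, the marginal of $\mu_t^A$ on $\La_{R-r_0}$ is Lipschitz in $t$. Let $f_t$ depend on $\La_{R-r_0}$ and be Lipschitz in $t$. Jensen's inequality under $\PP(\cdot|A)$, applied to the exponential martingale of $f$, gives
\begin{equation}\label{eq:cost}
\mu^A_{s'}(f_{s'})-\mu^A_s(f_s)-\int_s^{s'}\mu^A_t\Big(\partial_tf_t+\sum_bc_b\big(e^{\nabla_bf_t}-1\big)\Big)\dd t\le\cC(A).
\end{equation}

Constants $c,C$ depend only on $d,\bar c,r_0$, and exponents $C_d$ only on $d$. The scale $R$ is always large. We write $X\lessapprox Y$ for $X\le Y\log^CR$. A quantity is \emph{negligible} if it is $O(R^{-k})$ for every $k$.

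\subsection{Structural properties}

The method uses four properties, established in Section~\ref{sec:H}.

\smallskip\noindent
\textbf{(H0) Local equilibrium structure.} Let $\La$ be a union of $k$ disjoint cubes $B$ of side $n$. Let $\mathbf u:=(\bar\eta_B)_B$, let $\nu_{\mathbf u}$ be the product measure with these densities, and let $\bar\mu$ be the average of $\mu_\La$ over the permutations of sites within each cube. Then
\[
H(\mu_\La|\bar\mu)\le Cn^2\cD_\La(\mu),\qquad
\sum_{\mathbf u}\mu(\mathbf u)\,H\big(\mu_\La(\cdot|\mathbf u)\big|\nu_{\mathbf u}\big)\le Cn^2\cD_\La(\mu)+k\log(n^d+1).
\]

\noindent
\textbf{(H1) Microscopic stability.} Let $\rho$ be admissible, $r\le R/2$, $\log^2R\le M\le r^{1/3}$ and $0\le s'-s\le r^2/M^5$. For every local solution and every event $A$,
\[
\sup_{t\in[s,s']}H_{\La_{r/2}}(\mu^A_t|\rho)+\int_s^{s'}\cD_{\La_{r/2}}(\mu^A_t)\dd t
\le C\big(H_{\La_r}(\mu^A_s|\rho)+\cC(A)\big)+e^{-M}.
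\]

\noindent
\textbf{(H2) Macroscopic stability.} There are $\alpha_0\in(0,1)$ and $p_0>2$ with the following property. Let $\sD(t,x)$ be a smooth field of symmetric matrices on $\R\times\R^d$ with $I\le\sD\le\bar cI$. The fundamental solution $\Gamma(s,x;t,y)$ of $\partial_tu=\nabla\cdot\sD\nabla u$ is a probability density in $x$ and in $y$, bounded by $C(t-s)^{-d/2}e^{-c|x-y|^2/(t-s)}$. A solution with $|u|\le1$ on a parabolic cylinder of radius $\sigma$ satisfies, on the concentric cylinder $Q$ of half the radius,
\[
\sigma^{\alpha_0}[u]_{C^{\alpha_0}(Q)}+\sigma\Big(\frac1{|Q|}\int_Q|\nabla u|^{p_0}\Big)^{1/p_0}\le C.
\]
If moreover $\partial_t^j\nabla^k\sD=O(\sigma^{-2j-k})$ for all $j,k$, then $\partial_t^j\nabla^ku=O(\sigma^{-2j-k})$ on $Q$.

\smallskip\noindent
\textbf{(H3) Consistency.} Let $\ell$ be a large power of $3$ and $\Box$ the centred cube of side $\ell$. Let $\partial$ be the forward discrete gradient, and set
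\[
\eta^\ell_z:=\bar\eta_{z+\Box},\qquad
j^\ell_i:=\ell^{-d}\sum_{x\in\Box}c_{\{x,x+e_i\}}(\eta_x-\eta_{x+e_i}).
\]
There are $\gamma,\theta>0$, independent of $\ell$, as follows. For each $\rho\in[0,1]$ there are a symmetric matrix $I\le\sD^\rho\le\bar cI$, $\R^d$-valued functions $\varphi^\rho,w^\rho$ and a function $\omega^\rho\ge0$, all depending only on $\La_\ell$, such that $\nu_\rho(\varphi^\rho)=0$, $|\varphi^\rho|+\omega^\rho\le\ell^\theta$, and for all $\mu$ and $u\in[0,1]$,
\begin{gather*}
j^\ell+\cL\varphi^\rho=-\sD^\rho\,\partial\eta^\ell_0+w^\rho,\\
|\mu(w^\rho)|^2\le\ell^{-d}\cD_{\La_\ell}(\mu)\,\mu(\omega^\rho),\qquad
\nu_u(\omega^\rho)\le\chi(u)\big(\ell^{-\gamma}+\ell^\theta|u-\rho|\big).
\end{gather*}

\subsection{The main estimate}

\begin{theorem}\label{thm:main}
Assume \textbf{(HSC)}. There are $a_0,\beta_0>0$ such that the following holds for $\beta\in(0,\beta_0]$ and $R\ge R_0(\beta,d,\bar c,r_0)$. Consider any local solution in $\La_R$ with $t_*\ge R^2/(4\log^{10}R)$, and set
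\[
\ell_*:=R^{\frac2{d+2}-a_0\beta},\qquad n_*:=\tfrac12R^{1-\beta}.
\]
Then there is a random variable $\varrho\in[0,1]$, taking finitely many values, such that
\begin{equation}\label{eq:main}
\EE\Big\|\mathrm{Law}\big(\eta(t_*)|_{\La_{\ell_*}}\,\big|\,\varrho\big)-\nu_\varrho\Big\|_\TV\le R^{-\beta},\qquad
\EE\big|\varrho-\bar\eta_{\La_{n_*}}(t_*)\big|\le R^{-\beta/a_0}.
\end{equation}
\end{theorem}

\begin{remark}
The exponent $2/(d+2)$ cannot be increased. Take $c_b\equiv1$ on $\Z^d$ and the product initial law with density $\frac12+\frac14\sin(x_1/R)$. Let $\ell=R^{2/(d+2)+\varepsilon}\le R$ and $S:=\sum_{x\in\La_\ell}x_1\eta_x$. The mean density solves the discrete heat equation, so at time $R^2$ the mean of $S$ is at least $c\ell^{d+2}/R\gg\ell^{(d+2)/2}$. The sites are negatively correlated \cite[Chapter~VIII]{Lig85}. Splitting the sum according to the sign of $x_1$ shows that the variance of $S$ is $O(\ell^{d+2})$. Under any mixture of Bernoulli measures, $S$ has mean $0$ and variance $O(\ell^{d+2})$. Hence the total variation distance on $\La_\ell$ tends to $1$.
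\end{remark}

\section{Concrete applications}

\subsection{The infinite lattice}

Under \textbf{(HSC)}, $\cL$ generates a Feller process on $\{0,1\}^{\Z^d}$ \cite[Chapter~I]{Lig85}. Let $\mu_t$ be its law at time $t$.

\begin{theorem}[Liouville theorem and convergence to equilibrium]\label{thm:liouville}
Assume \textbf{(HSC)} and let $d\ge1$.
\begin{enumerate}
\item[(i)] The stationary measures are exactly the mixtures $\int\nu_\rho\,\pi({\rm d}\rho)$, where $\pi$ is a probability measure on $[0,1]$.
\item[(ii)] For each $\varepsilon>0$ there are $\alpha,t_1>0$ such that, for every initial law and every $t\ge t_1$, the marginal of $\mu_t$ on any box of radius $t^{1/(d+2)-\varepsilon}$ is within $t^{-\alpha}$ in total variation of such a mixture.
\item[(iii)] Let the process start from a configuration $\eta$ such that $R^{-d}\sum_x\phi(x/R)\eta_x\to\rho\int\phi$ as $R\to\infty$, for all $\phi\in C_c(\R^d)$. Then $\mu_t\to\nu_\rho$ weakly as $t\to\infty$.
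\end{enumerate}
\end{theorem}

\subsection{The torus}

Let $\mu^N_t$ be the law of the process on $\T^d_N$ with generator $N^2\cL$, and let $\alpha^N_\eta:=N^{-d}\sum_x\eta_x\delta_{x/N}$.

\begin{theorem}[Local equilibrium at every site]\label{thm:torus}
Assume \textbf{(HSC)} and fix $\varepsilon,t_1,k,\kappa,C_0>0$. There is $\alpha>0$ such that the following holds for large $N$, every initial law, every $t\ge t_1$ and every $x\in\T^d_N$.
\begin{enumerate}
\item[(i)] On the box of radius $N^{2/(d+2)-\varepsilon}$ around $x$, $\mu^N_t$ is within $N^{-\alpha}$ in total variation of a mixture of Bernoulli measures.
\item[(ii)] Suppose that $\int\|\alpha^N_\eta-f_t\|_{H^{-k}}\dd\mu^N_t\le C_0N^{-\kappa}$ for a $C_0$-Lipschitz $f_t:\T^d\to[0,1]$. Then on the box of radius $N^\alpha$ around $x$, $\mu_t^N$ is within $N^{-\alpha}$ in total variation of $\nu_{f_t(x/N)}$.
\end{enumerate}
\end{theorem}

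For smooth well-prepared data and bounded times, the hypothesis of (ii) is the quantitative hydrodynamic limit of \cite{FGW24}, with $f_t$ the solution of the hydrodynamic equation. Theorem~\ref{thm:main} also applies to open systems. Whatever the reservoirs, reversible or not, a steady state is in local equilibrium in the sense of \eqref{eq:main} at every site far from them.

\section{The abstract strategy}\label{sec:strategy}

In this section we deduce Theorem~\ref{thm:main} from \textbf{(H0)}--\textbf{(H3)}. A density profile of slope $1/R$ has entropy of order $r^{d+2}/R^2$ in $\La_r$, relative to the best constant density. We show that the true law obeys this bound, up to a small power of $R$, down to $r=R^{2/(d+2)}$. At each step we condition on a few block densities, past or future. This has a small cost and makes the coarse profile deterministic, so that only its mean has to be estimated.

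\subsection{The equation for the mean density}

\begin{lemma}\label{lem:local}
Let $B$ be a cube of side $L$ and $B^\circ:=\{z:z+\La_\ell\subset B\}$.
\begin{enumerate}
\item[(i)] If $|\Phi|\le1$ depends on $\La_\ell$ and $H:=H_B(\mu|\rho)$, then
\[\sum_{z\in B^\circ}|\mu(\tau_z\Phi)-\nu_\rho(\Phi)|\le\ell^C\big(\sqrt{\chi(\rho)|B|H}+H\big).\]
\item[(ii)] There are $\epsilon_z\ge0$ with $\sum_{z\in B^\circ}\epsilon_z\le\ell^C(L^2\cD_B(\mu)+\log L)$ and
\[\mu(\tau_z\omega^\rho)\le2\mu\big[\chi(\bar\eta_B)\big(\ell^{-\gamma}+\ell^\theta|\bar\eta_B-\rho|\big)\big]+\epsilon_z.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sd_z$ be the Hellinger distance between $\mu$ and $\nu_\rho$ on $z+\La_\ell$. By superadditivity, $\sum_z\sd_z^2\le|\La_\ell|H$. The complement of the most likely configuration on $\La_\ell$ has $\nu_\rho$-measure at most $2|\La_\ell|\chi(\rho)$. Summing $|\mu-\nu_\rho|$ over this complement bounds the total variation distance by $\sd_z(\sd_z+2\sqrt{2|\La_\ell|\chi(\rho)})$. This gives (i).

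For (ii), the inequality $\mu\le2\nu+2(\sqrt\mu-\sqrt\nu)^2$ gives $\mu(\omega^\rho)\le2\nu(\omega^\rho)+2\ell^\theta\sd(\mu,\nu)^2$. Apply it on $z+\La_\ell$ to $\mu(\cdot|\bar\eta_B=u)$ and $\nu_u$, average over $u$, and use superadditivity, \textbf{(H0)} and \textbf{(H3)}.
\end{proof}

\begin{lemma}\label{lem:mean}
Let $20\ell\le r\le R/2$, $\mu_t:=\mu^A_t$ and $m_t(z):=\mu_t(\eta^\ell_z)$. Let $\psi_t(z)$ be smooth in $t\in[s,s']$ and supported in $\La_{r/4}$. Let $(\zeta_Q(t,z))_Q$ be a smooth locally finite partition of unity and let $\rho_Q\in[0,1]$. Set
\[
\sD:=\sum_Q\zeta_Q\sD^{\rho_Q},\qquad\Omega(t,z):=\sum_Q\zeta_Q\,\mu_t(\tau_z\omega^{\rho_Q}).
\]
Then, for every constant $\rho$,
\[
\Big|\sum_z\psi_{s'}(m_{s'}-\rho)-\sum_z\psi_s(m_s-\rho)\Big|\le\cR_0+\cR_1+\cR_2+\cR_3,
\]
where, with $\operatorname{div}$ the backward discrete divergence and all integrals over $[s,s']$,
\begin{align*}
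\cR_0&:=\int\sum_z|m_t-\rho|\,|\partial_t\psi+\operatorname{div}(\sD\,\partial\psi)|\dd t,\\
\cR_1&:=C\Big(\int\cD_{\La_{r/2}}(\mu_t)\dd t\Big)^{1/2}\Big(\int\sum_z|\partial\psi|^2\,\Omega\dd t\Big)^{1/2},\\
\cR_2&:=\sum_{t\in\{s,s'\}}\sum_{z,Q}|\zeta_Q\partial\psi|\,|\mu_t(\tau_z\varphi^{\rho_Q})|+\int\sum_{z,Q}|\partial_t(\zeta_Q\partial\psi)|\,|\mu_t(\tau_z\varphi^{\rho_Q})|\dd t,\\
\cR_3&:=\ell^C\|\partial\psi\|_\infty\big(\sqrt{\cC(A)\mathcal N}+\cC(A)\big),\qquad
\mathcal N:=\int\sum_{b\subset\La_{r/3}}\mu_t(\eta^b\ne\eta)\dd t.
\end{align*}
\end{lemma}

\begin{proof}
Let $\Psi:=\sum_z\psi(z)(\eta^\ell_z-\rho)+\sum_{z,Q}\zeta_Q\partial\psi\cdot\tau_z\varphi^{\rho_Q}$. Since $\cL\sum_z\psi\eta_z^\ell=\sum_z\partial\psi\cdot\tau_zj^\ell$, property \textbf{(H3)} and a summation by parts give
\[
\cL\Psi=\sum_z(\eta^\ell_z-\rho)\operatorname{div}(\sD\,\partial\psi)+\sum_{z,Q}\zeta_Q\partial\psi\cdot\tau_zw^{\rho_Q}.
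\]
Also $|\nabla_b\Psi|\le G\,\mathbf 1\{\eta^b\neq\eta\}$ with $G:=\ell^C\|\partial\psi\|_\infty$. Apply \eqref{eq:cost} to $f=\pm\lambda\Psi$ with $0<\lambda\le1/G$, and use $e^x-1\le x+x^2$ on $[-1,1]$:
\[
\Big|\mu_{s'}(\Psi)-\mu_s(\Psi)-\int\mu_t(\partial_t\Psi+\cL\Psi)\dd t\Big|\le\frac{\cC(A)}\lambda+\bar c\lambda G^2\mathcal N.
\]
Optimising in $\lambda$ gives $\cR_3$. The terms containing $\varphi$ give $\cR_2$. Those containing $w$ give $\cR_1$, by \textbf{(H3)}, Cauchy--Schwarz and $\sum_z\ell^{-d}\cD_{z+\La_\ell}\le C\cD_{\La_{r/2}}$.
\end{proof}

We apply this lemma to functions $\psi_t$ on $\R^d$ as follows. We multiply by a smooth cut-off, equal to $1$ on $[-r/8,r/8]^d$ and supported in $[-r/5,r/5]^d$, and then average over the unit cubes $z+[0,1)^d$. Sites are identified with these cubes, so that sums against $m_t$ become integrals.

\subsection{Flat events}

Set $T(r):=r^2/\log^{10}R$ and $I(r):=[t_*-T(r),t_*-T(r)/2]$. Let $\rho$ be admissible, $E\ge1$ and $\log^6R\le r\le R/2$. An event $A$ is \emph{$(r,\rho,E)$-flat} if there is $s\in I(r)$ such that
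\[
\PP\big(A\cap\{\eta(s)|_{\La_r}=\xi\}\big)\le e^E\nu_\rho(\xi)\qquad\text{for all }\xi\in\{0,1\}^{\La_r}.
\]
Flatness passes to smaller events and to larger $E$.

\begin{lemma}\label{lem:flat}
If $A$ is $(r,\rho,E)$-flat at time $s$, then for $t\in[s,t_*]$ and $S\subset\{0,1\}^{\La_{r/2}}$,
\begin{gather}
H_{\La_{r/2}}(\mu^A_t|\rho)+\int_s^{t_*}\cD_{\La_{r/2}}(\mu^A_{t'})\dd t'\le C(E+\cC(A)),\label{eq:flat1}\\
\PP\big(A\cap\{\eta(t)\in S\}\big)\le e^E\nu_\rho(S)^c.\label{eq:flat2}
\end{gather}
\end{lemma}

\begin{proof}
Flatness gives $H_{\La_r}(\mu^A_s|\rho)\le E+\cC(A)$, so \eqref{eq:flat1} is \textbf{(H1)} with $M=\log^2R$. Now apply \eqref{eq:flat1} to $A':=A\cap\{\eta(t)\in S\}$. Since $\mu_t^{A'}$ is carried by $S$, we get $-\log\nu_\rho(S)\le C(E+\cC(A'))$, which is \eqref{eq:flat2}.
\end{proof}

From now on $K$ is a fixed positive power of $R$.

\begin{lemma}\label{lem:select}
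Let $K^{d+2}\le r'\le R/K$. Tile a cube $\La$, with $\La_{r'}\subset\La\subset\La_{2r'}$, by \emph{cells} $B$ of side $n:=\lfloor r'/K^{d+1}\rfloor$. Suppose that $\int_{I(r')}\cD_\La(\mu^A_t)\dd t\le X$.
\begin{enumerate}
\item[(i)] There are $s'\in I(r')$ and $\mathbf u=(\rho_B)_B$ such that $A':=A\cap\{\bar\eta_B(s')=\rho_B\text{ for all }B\}$ satisfies
\[\cC(A')\le\cC(A)+K^{C_d},\qquad H':=H\big((\mu^{A'}_{s'})_\La\big|\nu_{\mathbf u}\big)\lessapprox K^{-2d-2}X+K^{C_d}.\]
\item[(ii)] Let $v\in[0,1]$ and let $\rho'$ be the closest admissible density. Some event $A'\cap\{\eta(s')\in S\}$ of probability at least $\PP(A')/2$ is $(r',\rho',E')$-flat, with
\[E'\lessapprox1+H'+\sum_B|B|\,\sd(\rho_B,v)^2.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $s'$ with $\cD_\La(\mu^A_{s'})\le2X/T(r')$. By \textbf{(H0)} and Markov's inequality, the values of $\mathbf u$ for which the bound on $H'$ holds have total $\mu^A_{s'}$-measure at least $1/2$. There are at most $\exp(K^{C_d})$ values, and we take the most likely of these. This proves (i).

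Since the cell densities are constant on $A'$, we have $H_\La(\mu^{A'}_{s'}|\rho')=H'+\sum_B|B|H(\rho_B|\rho')=:H''$. Let $F$ be the density of $\mu_{s'}^{A'}$ on $\La_{r'}$ with respect to $\nu_{\rho'}$. Then $\mu^{A'}_{s'}(\log_+F)\le H''+1$. So $S:=\{\log F\le2H''+2\}$ has measure at least $1/2$ and gives flatness with $E'=2H''+2$. We conclude by \eqref{eq:hell} and $\sd(v,\rho')^2\le2R^{-d}$.
\end{proof}

\subsection{The nonlinear step}

The first step starts from no information and gains a small power.

\begin{proposition}\label{prop:nonlinear}
There is $a<\infty$ such that the following holds for small $\beta>0$, $K=R^\beta$, $r'=R/K$ and large $R$. Every event $A$ with $\cC(A)\le R^{1/2}$ contains an event of cost at most $\cC(A)+K^a$ which is $(r',\rho',K^{-1/a}r'^d)$-flat for some $\rho'$. This event is determined by $A$ and the trajectory up to time $t_*-T(r')/4$.
\end{proposition}

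\begin{proof}
Let $s:=t_*-T(R/2)$, and let $n$ be as in Lemma~\ref{lem:select}. Let $\ell$ be the least power of $3$ above $K^{a_1}$, and set
\[
\sigma:=R/K^{d+3},\qquad L:=\lceil R\ell^{-a_2}\rceil,\qquad\delta:=L/R,\qquad\tau:=R^2\delta^{d+6}.
\]
The large constants $a_1,a_2$ are fixed in Step 4. The exponent in $K^C$ may depend on them, while those in $\ell^C$ and $K^{C_d}$ do not. For small $\beta$ we have $\ell\ll\sqrt\tau\ll L\ll\sigma\ll n$. By \textbf{(H1)} with $\rho=1/2$,
\begin{equation}\label{eq:crude}
\int_s^{t_*}\cD_{\La_{R/4}}(\mu^{A'}_t)\dd t\le CR^d\qquad\text{whenever }\cC(A')\le R^{2/3}.
\end{equation}

\emph{Step 1: block densities vary slowly.} Let $B\subset\La_{R/5}$ be a translate of $\La_{2L}$. Smoothing $\mathbf 1_B/|B|$ over an inner layer of width $\delta L$ gives $\Phi=\sum_x\psi(x)\eta_x$ with $|\Phi-\bar\eta_B|\le C\delta$ and $|\partial\psi|\le C/(\delta L^{d+1})$. Thus $R^d\|\partial\psi\|_\infty\le1$ and $R^d\tau\|\partial\psi\|_2^2\le C\delta^2$. Let $\cC(A')\le R^{2/3}$, and let $t,t'\in[s,t_*]$ with $|t-t'|\le\tau$. By \eqref{eq:cost} for $f=\pm R^d\Phi$, together with \eqref{eq:anti} and \eqref{eq:crude},
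\[
|\mu^{A'}_{t'}(\Phi)-\mu^{A'}_t(\Phi)|\le R^{-d}\cC(A')+C\|\partial\psi\|_2(\tau R^d)^{1/2}+CR^d\tau\|\partial\psi\|_2^2\le C\delta.
\]
Therefore, for a large constant $C'$, the events $\{\pm(\bar\eta_B(t')-\bar\eta_B(t))>C'\delta\}$ have cost greater than $R^{2/3}$. It follows that
\begin{equation}\label{eq:slow}
\EE\big[|\bar\eta_B(t')-\bar\eta_B(t)|\,\big|\,A'\big]\le C\delta\qquad\text{whenever }\cC(A')\le2R^{1/2}.
\end{equation}

\emph{Step 2: freezing the coefficients.} Let $Q=(t_Q,y_Q)$ range over $(s+\tau\Z)\times L\Z^d$, and let $B_Q:=y_Q+\La_{2L}$. Take a smooth partition of unity $(\zeta_Q)$, made of rescaled translates of one function, with $\zeta_Q$ supported in $\{|t-t_Q|<\tau,\ |x-y_Q|_\infty<L\}$.

Consider the $Q$ with $s\le t_Q\le t_*-T(r')/4$ and $y_Q\in\La_{R/6}$. The corresponding family $(\bar\eta_{B_Q}(t_Q))_Q$ takes at most $\exp(K^C)$ values. We intersect $A$ with the event that it takes its most likely value $(\rho_Q)_Q$ given $A$. For the other $Q$ we set $\rho_Q:=1/2$. We then apply Lemma~\ref{lem:select}(i) with $X=CR^d$. This yields $s'$, cell densities $\rho_B$, and an event $A'$ with
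\[
\cC(A')\le\cC(A)+K^C\le2R^{1/2},\qquad H'\lessapprox K^{-d-2}r'^d.
\]
We now work under $A'$. The field $\sD:=\sum_Q\zeta_Q\sD^{\rho_Q}$ is deterministic, and smooth at the parabolic scale $\sqrt\tau$.

\emph{Step 3: the test function.} For a cell $B$, let
\[
\psi^B_t(x):=\frac1{|B|}\int_B\Gamma(t,x;s'+\sigma^2,y)\dd y.
\]
This is a probability density bounded by $n^{-d}$, and it solves $\partial_t\psi+\nabla\cdot\sD\nabla\psi=0$. Applying \textbf{(H2)} backwards in time, at the scales $\sigma$ and $\sqrt\tau$, we get for $t\in[s,s']$
\[
\Big(R^{-d-2}\int_s^{s'}\!\!\int_{[-R,R]^d}|\nabla\psi^B|^{p_0}\Big)^{1/p_0}\le\frac{K^{C_d}}{R^{d+1}},\qquad
|\partial_t^j\nabla^k\psi^B|\le\frac{K^C}{R^{d+2j+k}}\quad(2j+k\le4).
\]
Since $t_*-s\le R^2/\log^{10}R$, the Gaussian bound makes $\psi^B$ and these derivatives negligible for $|x|_\infty\ge R/20$. It also gives $\|\psi^B_{s'}-\mathbf 1_B/|B|\|_{L^1}\le C\sigma/n\le C/K$.

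\emph{Step 4: the errors.} Apply Lemma~\ref{lem:mean} with $r=R/2$ and $\rho=0$. By Taylor's formula and the bounds above, $\cR_0+\cR_2\le K^C/R$. Since $\mathcal N\le CR^{d+2}$, we have $\cR_3\le K^CR^{-1/4}$.

For $\cR_1$, let $\|\cdot\|_q$ be the $L^q$ norm on $[s,s']\times\La_{R/7}$, the measure being divided by $R^{d+2}$. Lemma~\ref{lem:local}(ii) in the cubes $B_Q$, with \eqref{eq:slow} and \eqref{eq:crude}, gives
\[
\|(\Omega-\ell^{-\gamma})_+\|_1\le\ell^C\big(\delta+\delta^2+L^{-d}\log R\big)\le3\ell^C\delta.
\]
Moreover $\Omega\le\ell^\theta$. H\"older's inequality with $q:=p_0/(p_0-2)$ then yields
\[
\cR_1^2\le K^{C_d}\|\Omega\|_q\le CK^{C_d}\big(\ell^{-\gamma}+\ell^C\delta^{1/q}\big).
\]
We choose $a_1$, and then $a_2$, so that this is at most $K^{-2}$. For small $\beta$ we obtain
\begin{equation}\label{eq:rep}
\Big|\rho_B-\int\psi^B_s\,\tilde m_s\Big|\le\frac CK,\qquad\tilde m_s:=m_s\mathbf 1_{\La_{R/8}}.
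\end{equation}

\emph{Step 5: conclusion.} The function $(t,y)\mapsto\int\Gamma(s,x;t,y)\tilde m_s(x)\dd x$ is a solution with values in $[0,1]$. The integral in \eqref{eq:rep} is its average over $B$ at time $s'+\sigma^2$, and $s'-s\ge T(R/2)/2$. The H\"older bound in \textbf{(H2)} thus gives $|\rho_B-\rho_{B'}|\lessapprox K^{-\alpha_0}$ for all cells $B,B'$. Lemma~\ref{lem:select}(ii), with $v$ equal to one of the $\rho_B$, gives flatness with $E'\lessapprox K^{-\alpha_0}r'^d$.
\end{proof}

\subsection{The linear step}

Once the entropy per site is small, we compare with a constant-coefficient equation and gain the optimal factor. All errors must now be small relative to the current entropy, uniformly as the density approaches $0$ or $1$.

\begin{proposition}\label{prop:linear}
There is $a<\infty$ such that the following holds for $\kappa>0$, $K=R^\kappa$ and large $R$. Let $A$ be $(r,\rho,E)$-flat with
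\begin{equation}\label{eq:range}
K^a(1+\cC(A))\le E\le K^{-a}r^d,
\end{equation}
and let $r':=r/K$. Then $A$ contains an event of cost at most $\cC(A)+K^a$ which is $(r',\rho',K^{-d-2}E\log^aR)$-flat, where $|\rho'-\rho|\lessapprox(E/r^d)^{1/2}$. This event is determined by $A$ and the trajectory up to time $t_*-T(r')/2$.
\end{proposition}

\begin{proof}
Let $s$ be the time of flatness, and put
\[
\se:=E/r^d,\qquad\chi:=\chi(\rho),\qquad\fa:=\sqrt{\chi\se}+\se.
\]
Let $\ell$ be the least power of $3$ above $K^{a_1}$ and $L:=\lceil r\ell^{-a_2}\rceil$. We choose $a_1$, $a_2$ and $a$ large, in this order, with the same convention on exponents as before. By \eqref{eq:range}, $r^d\ge K^{2a}$.

By \eqref{eq:flat1}, Lemma~\ref{lem:select}(i) applies with $X=CE$. It yields $s'$, $(\rho_B)$ and $A'$ with
\[
\cC(A')\le K^{C_d-a}E\le E,\qquad H'\lessapprox K^{-d-2}E,\qquad T(r)/4\le s'-s\le T(r).
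\]
Write $\mu_t:=\mu^{A'}_t$. By \eqref{eq:flat1} for $A'$ and Lemma~\ref{lem:local}(i), every $|\Phi|\le1$ depending on $\La_\ell$ satisfies
\begin{equation}\label{eq:near}
\sum_{z\in\La_{r/3}}|\mu_t(\tau_z\Phi)-\nu_\rho(\Phi)|\le\ell^Cr^d\fa\qquad(s\le t\le s').
\end{equation}
The same argument on single sites gives $\sum_{x\in\La_{r/2}}|\mu_t(\eta_x)-\rho|\le Cr^d\fa$.

\emph{Step 1: the flux error.} We claim that
\begin{equation}\label{eq:omega}
\int_s^{s'}\sum_{z\in\La_{r/3}}\mu_t(\tau_z\omega^\rho)\dd t\le C\ell^{-\gamma}r^{d+2}(\chi+\se).
\end{equation}
Apply Lemma~\ref{lem:local}(ii) in the cubes $B=y+\La_{2L}$, $y\in L\Z^d$, that meet $\La_{r/3}$. The terms $\epsilon_z$ contribute at most $\ell^C(L^2E+r^2(r/L)^d\log R)$. This is less than $\ell^{-\gamma}r^2E$ when $a_2$ and then $a$ are large.

By Hoeffding's inequality, the set $\{|\bar\eta_B-\rho|>\ell^{-\theta-\gamma}\}$ has $\nu_\rho$-measure at most $2\exp(-K^{a-C}E)$. By \eqref{eq:flat2} its $\mu_t$-measure is at most $e^{-E}$, which is negligible. Outside this set, $\ell^{-\gamma}+\ell^\theta|\bar\eta_B-\rho|\le2\ell^{-\gamma}$. Finally, concavity gives $\mu_t[\chi(\bar\eta_B)]\le\chi+|\mu_t(\bar\eta_B)-\rho|$, whose average over $B$ is at most $C(\chi+\se)$. This proves \eqref{eq:omega}.

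\emph{Step 2: comparison with the heat flow.} Let $g_t$ be the heat kernel of $\nabla\cdot\sD^\rho\nabla$. For a cell $B$, let $k_B$ be a smooth probability density supported in the middle half of $B$, with $\nabla^jk_B=O(n^{-d-j})$. Set $\psi_t:=g_{s'-t}*k_B$. Then $|\partial_t^j\nabla^k\psi|\le K^{C_d}r^{-d-2j-k}$ for $2j+k\le4$, and these derivatives are negligible for $|x|_\infty\ge r/10$.

Apply Lemma~\ref{lem:mean} with the trivial partition of unity and the single density $\rho$. By \eqref{eq:near} and $\nu_\rho(\varphi^\rho)=0$, we have $\cR_0+\cR_2\le K^C\fa/r$ and $\mathcal N\le\ell^Cr^{d+2}(\chi+\se)$. Hence $\cR_3\le K^C(\cC(A')/E)^{1/2}\fa$. By \eqref{eq:flat1} and \eqref{eq:omega}, $\cR_1^2\le K^{C_d}\ell^{-\gamma}\fa^2$. Let $\tilde m$ equal $m_s$ on $\La_{r/4}$ and $\rho$ elsewhere, let $g:=g_{s'-s}$, and let $v:=g*\tilde m$. For $a_1$ and $a$ large we obtain
\begin{equation}\label{eq:heat}
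|u_B-v_B|\le K^{-2}\fa,\qquad\text{where }u_B:=\int k_B\,m_{s'},\quad v_B:=\int k_B\,v.
\end{equation}

\emph{Step 3: regularity of $v$ in the Hellinger distance.} By convexity and superadditivity, $\int\sd(\tilde m,\rho)^2\le CE$. Since $g\lessapprox r^{-d}$, convexity gives
\begin{equation}\label{eq:vrho}
\sd(v(y),\rho)^2\lessapprox\se\qquad\text{for all }y.
\end{equation}
Write $\nabla v(y)=\int\nabla g(y-x)(\tilde m(x)-v(y))\dd x$ and factor the difference as a difference of squares. By Cauchy--Schwarz,
\[
|\nabla v(y)|^2\le4v(y)\int\frac{|\nabla g|^2}{g}(y-x)\Big(\sqrt{\tilde m(x)}-\sqrt{v(y)}\Big)^2\dd x\lessapprox v(y)\,\frac{\se}{r^2}.
\]
In the last step we inserted $\sqrt\rho$ and used \eqref{eq:vrho}, $|\nabla g|^2/g\lessapprox r^{-d-2}$ and $\int|\nabla g|^2/g\lessapprox r^{-2}$. The same bound holds for $1-v$. So $\sqrt v$ and $\sqrt{1-v}$ have Lipschitz constants $\lessapprox\sqrt\se/r$, and
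\[
\sd(v_B,v(0))^2\lessapprox K^{-2}\se.
\]

\emph{Step 4: conclusion.} By \eqref{eq:vrho}, $\chi\lessapprox\chi(v_B)+\se$. We insert this in \eqref{eq:heat} and use \eqref{eq:hell}, distinguishing $\chi(v_B)\ge\se$ from $\chi(v_B)<\se$. This gives $\sd(u_B,v_B)^2\lessapprox K^{-2}\se$.

Next, $u_B$ is a convex combination of the numbers $\mu_{s'}(\eta_x)$, $x\in B$, with weights at most $C/|B|$. By convexity and superadditivity, $\sum_B|B|\sd(u_B,\rho_B)^2\le CH'$. The triangle inequality now gives
\[
\sum_B|B|\,\sd(\rho_B,v(0))^2\lessapprox H'+r'^dK^{-2}\se\lessapprox K^{-d-2}E.
\]
We conclude by Lemma~\ref{lem:select}(ii), applied with the density $v(0)$, and by \eqref{eq:vrho}.
\end{proof}

\subsection{The iteration}

Let $a\ge d+3$ be large enough for both propositions, and let $\beta$ be small. Set
\[
K:=R^{\beta/a^2},\qquad r_j:=R^{1-\beta}K^{1-j}\quad(j\ge1),\qquad E_*:=R^{(a+1)\beta},
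\]
\[
E_1:=R^{-\beta/a}r_1^d,\qquad E_{j+1}:=\max\{K^{-d-2}E_j\log^aR,\ E_*\}.
\]
Let $J$ be the last index with $r_J\ge R^{2/(d+2)}$. It is bounded independently of $R$. For $j\le J$ we have $E_*\le E_j\le K^{-a}r_j^d$. Moreover $E_J=E_*$, because
\[
r_1^d(r_J/r_1)^{d+2}\le K^{d+2}R^{2\beta}\le R^{3\beta}.
\]

Let $t_0:=t_*-T(r_J)/4$, and take $A\in\cF_{t_0}$ with $\cC(A)\le R^\beta$. Apply Proposition~\ref{prop:nonlinear} once, and then Proposition~\ref{prop:linear} $J-1$ times. The cost stays below $3R^{a\beta}$, so \eqref{eq:range} holds at each step. We obtain an event $A'\subset A$ in $\cF_{t_0}$, with $\cC(A')\le E_*$, which is $(r_j,\rho_j,E_j)$-flat for every $j\le J$. The densities satisfy $|\rho_J-\rho_1|\lessapprox R^{-\beta/(2a)}$.

By Hoeffding's inequality and \eqref{eq:flat2} at the scale $r_1=2n_*$, we have $|\bar\eta_{\La_{n_*}}(t_*)-\rho_1|\le CR^{-\beta/(2a)}$ outside an event of negligible probability given $A'$. Hence
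\begin{equation}\label{eq:ident}
\EE\big[|\bar\eta_{\La_{n_*}}(t_*)-\rho_J|\,\big|\,A'\big]\lessapprox R^{-\beta/(2a)}.
\end{equation}

We start with $A$ equal to the whole space, remove $A'$, and repeat with what is left, as long as its probability is at least $\exp(-R^\beta)$. Each round removes probability at least $e^{-E_*}$, so this produces finitely many disjoint events $A_i\in\cF_{t_0}$. Define $\varrho$ as the corresponding $\rho_J$ on $A_i$, and as $1/2$ on the remainder. Then \eqref{eq:ident} gives the second bound in \eqref{eq:main}, with $a_0:=11(a+1)$.

\subsection{The final time}

Fix one of the $A_i$, and write $\mu_t:=\mu^{A_i}_t$, $r:=r_J$, $\rho:=\rho_J$ and $E:=E_*$. By convexity of the total variation distance, it remains to prove
\begin{equation}\label{eq:goal}
\|(\mu_{t_*})_{\La_{\ell_*}}-\nu_\rho\|_\TV\le C/E.
\end{equation}
By \eqref{eq:flat1} the Dirichlet form is small at most times. To reach the prescribed time $t_*$, we show that $\mu_t$ varies slowly.

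By \eqref{eq:flat2}, $\mu_t(S)\le e^{2E}\nu_\rho(S)^c$ for $t\in[t_0,t_*]$. Let $p:=2E/c$, and let $\|\cdot\|_p$ now be the norm of $L^p(\nu_\rho)$. If $\Phi$ depends on $\La_{r/2}$ and $\|\Phi\|_p=1$, then $\mu_t(|\Phi|>x)\le(e/x)^{2E}$. Therefore
\begin{equation}\label{eq:Lp}
\mu_t(|\Phi|)\le C\|\Phi\|_p\qquad\text{for all $\Phi$ depending on }\La_{r/2}.
\end{equation}

Let $P_u$ be the semigroup of $\cL$ on the torus of side $\lceil4R\rceil$. Let $\Pi$ be the conditional expectation under $\nu_\rho$ given the sites of $\La_{r/4}$. Set $M:=E^2$ and $\bar T:=(r/4)^2M^{-5}$, so that $\bar T\le t_*-t_0$. We claim that
\begin{equation}\label{eq:loc}
\|(1-\Pi)P_u\Phi\|_p\ \text{ is negligible if $u\le\bar T$, $|\Phi|\le1$ and $\Phi$ depends on }\La_{r/8}.
\end{equation}
Indeed, let $G:=(1-\Pi)\operatorname{sign}((1-\Pi)P_u\Phi)$, and start the process on the torus from $(1+G/2)\nu_\rho$. It is a local solution whose initial marginal on $\La_{r/4}$ is $\nu_\rho$. By \textbf{(H1)} with zero cost, its entropy in $\La_{r/8}$ at time $u$ is at most $e^{-M}$. Hence
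\[
\|(1-\Pi)P_u\Phi\|_1=\nu_\rho(G\,P_u\Phi)\le4e^{-M/2}.
\]
The function is bounded by $2$ and $M/p=cE/2$, so \eqref{eq:loc} follows.

Now let $|\Phi|\le1$ depend on $\La_{r/16}$. The function
\[
\cL\Pi P_u\Phi-\Pi\cL P_u\Phi=-\cL(1-\Pi)P_u\Phi+(1-\Pi)P_u\cL\Phi
\]
depends on $\La_{r/2}$. It is negligible in $L^p$, by \eqref{eq:loc} and because $\cL$ has norm at most $CR^d$ on $L^p$ and on $L^\infty$. Since $A_i\in\cF_{t_0}$, the conditioned process solves the martingale problem after $t_0$. Let $\bar t:=t_*-\bar T$ and $t\in[\bar t,t_*]$. Integrating the derivative of $t'\mapsto\mu_{t'}(\Pi P_{t-t'}\Phi)$ and using \eqref{eq:Lp}, we find that $\mu_t(\Phi)-\mu_{\bar t}(\Pi P_{t-\bar t}\Phi)$ is negligible.

For $p\ge2$, a symmetric Markov semigroup extends to an analytic contraction semigroup on $L^p$ in the sector $|\arg z|<\pi/p$ \cite[Chapter~III]{Ste70}. Cauchy's formula then gives $\|\partial_uP_u\Phi\|_p\le Cp/u$. With \eqref{eq:Lp}, this yields
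\begin{equation}\label{eq:time}
|\mu_{t_*}(\Phi)-\mu_t(\Phi)|\le C/E\qquad\text{for }t\in[t_*-\bar T/E^2,t_*].
\end{equation}

By \eqref{eq:flat1}, this interval contains a time $t$ with $\cD_{\La_{r/2}}(\mu_t)\le CE^{13}/r^2$. Let $\La:=\La_{r/E^8}$, and let $\bar\mu$ be the symmetrisation of $(\mu_t)_\La$. By \textbf{(H0)}, $H((\mu_t)_\La|\bar\mu)\le CE^{-3}$. By convexity and \eqref{eq:flat1}, $H_\La(\bar\mu|\rho)\le CE$.

Since $\ell_*\le r/E^{11}$, the cube $\La$ contains at least $cE^3$ disjoint translates of $\La_{\ell_*}$, and $\bar\mu$ has the same marginal on each of them. By superadditivity, $H_{\La_{\ell_*}}(\bar\mu|\rho)\le CE^{-2}$. So $\mu_t$ is within $C/E$ of $\nu_\rho$ on $\La_{\ell_*}$. Together with \eqref{eq:time}, this proves \eqref{eq:goal} and Theorem~\ref{thm:main}. \qed

\section{Proof of the structural properties}\label{sec:H}

\subsection{Local equilibrium structure -- (H0)}

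For one cube, the first inequality is the logarithmic Sobolev inequality for simple exclusion, whose constant is $Cn^2$ uniformly in the number of particles \cite{Yau97}. For several cubes it follows by tensorisation at fixed $\mathbf u$. Replacing $\bar\mu(\cdot|\mathbf u)$ by $\nu_{\mathbf u}$ adds $-\log\nu_{\mathbf u}(\mathbf u)$ to the entropy. This is at most $k\log(n^d+1)$, since $m$ is the mode of the binomial law with parameters $n^d$ and $m/n^d$.

\subsection{Microscopic stability -- (H1)}

The constant curve $\nu_\rho$ satisfies \eqref{eq:cost} with zero cost, because $e^x-1\ge x$ and $\nu_\rho$ is stationary. Hence $\mu_t:=(1-\delta)\mu^A_t+\delta\nu_\rho$ satisfies \eqref{eq:cost}. We prove the estimate for $\mu_t$ and let $\delta\to0$.

Let $F_n>0$ be the density of $\mu_t$ on $\La_n$ with respect to $\nu_\rho$. Abbreviate $H_n:=H_{\La_n}(\mu_t|\rho)$ and $\cD_n:=\cD_{\La_n}(\mu_t)$. Set
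\[
W:=\lfloor r/(40M)\rfloor,\qquad n_k:=\lfloor r/2\rfloor+k(W+2r_0),\qquad
Z_k:=\sup_{[s,s']}H_{n_k}+\int_s^{s'}\cD_{n_k}\dd t,
\]
for $0\le k\le\lceil4M\rceil$, so that $n_k\le r$. We have $Z_k\le R^C$ and $M\ge\log^2R$. By iteration, it is therefore enough to show
\begin{equation}\label{eq:rec}
Z_k\le C\big(H_{\La_r}(\mu_s|\rho)+\cC(A)\big)+\tfrac12Z_{k+1}+R^Ce^{-2M}.
\end{equation}

\emph{Step 1: the test function.} Let $n$ range over the $W$ integers starting at $n_k+r_0$. We use \eqref{eq:cost} with
\[
f:=\frac1{4W}\sum_n\log F_n,\qquad\text{for which}\quad\mu_t(f)=\frac1{4W}\sum_nH_n,\quad\mu_t(\partial_tf)=0.
\]
Let $X_{b,n}:=\nabla_b\log F_n$. It changes sign under $\eta\mapsto\eta^b$, and vanishes unless $b$ meets $\La_n$. If $b$ meets $\La_n$, call $(b,n)$ an \emph{interior} pair when $b$ and the support of $c_b$ lie in $\La_n$, and a \emph{boundary} pair otherwise. Each $b$ belongs to at most $r_0$ boundary pairs. With $\lambda:=r_0/(2W)$, convexity of the exponential gives
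\[
e^{\nabla_bf}-1\le\frac1{2W}\sum_{n:\text{ interior}}\big(e^{X_{b,n}/2}-1\big)+\frac1{2r_0}\sum_{n:\text{ boundary}}\big(e^{\lambda X_{b,n}}-1\big).
\]
For an interior pair,
\[
\mu_t\big(c_b(e^{X_{b,n}/2}-1)\big)=-\tfrac12\nu_\rho\big(c_b(\nabla_b\sqrt{F_n})^2\big)\le-\tfrac12\cD^b_{\La_n}.
\]
The bonds of $\La_{n_k}$ are interior for every $n$, so the interior pairs contribute at most $-\frac14\cD_{n_k}$.

\emph{Step 2: one boundary pair.} Write $X:=X_{b,n}$ and $Y_{b,n}:=\mu_t\big((e^{\lambda X}-1)_+^2\big)$. Group the configurations on $\La_{n_{k+1}}$ into pairs $\{\xi,\xi^b\}$ with $y:=e^{\lambda X(\xi)}-1\ge0$, and let $q,q'$ be the probabilities of $\xi,\xi^b$. Such a pair contributes to $\mu_t(c_b(e^{\lambda X}-1))$ the amount
\[
c_b(\xi)\,y\Big(q-\frac{q'}{1+y}\Big)\le\bar c\,y\big((q-q')_++qy\big)\le\bar c\big(2y\sqrt q\,|\sqrt q-\sqrt{q'}|+qy^2\big).
\]
Summing over the pairs,
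\begin{equation}\label{eq:pair}
\mu_t\big(c_b(e^{\lambda X}-1)\big)\le\bar c\Big(2\big(Y_{b,n}\,\cD^b_{\La_{n_{k+1}}}\big)^{1/2}+Y_{b,n}\Big).
\end{equation}

Let $F:=F_n$, and let $G$ be the density of $\mu_t$ on $\La_n\cup b$. This set has at most one more site than $\La_n$ and $\rho$ is admissible, so $G\le R^dF$. Hence $\mu_t(e^X)\le R^d$, and the event $\{X>4M\}$ contributes at most $R^de^{-2M}$ to $Y_{b,n}$. For $0\le X\le4M$ we have $e^{\lambda X}-1\le8\lambda M\min(1,X)$, because $4\lambda M\le1$. The inequality $\min(1,|\log x|)\le3|\sqrt x-1|$ gives
\[
\sqrt G\,\min(1,|X|)\le|\sqrt G-\sqrt F|+3|\nabla_b\sqrt F|.
\]
In $L^2(\nu_\rho)$ we have
\[
\|\nabla_b\sqrt F\|\le\|\nabla_b\sqrt G\|+2\|\sqrt G-\sqrt F\|,\qquad
\|\sqrt G-\sqrt F\|^2\le H_{\La_n\cup b}-H_n.
\]
Since $\lambda\le CM/r$, we conclude that
\[
Y_{b,n}\le C\frac{M^4}{r^2}\Big(\cD^b_{\La_{n_{k+1}}}+H_{\La_n\cup b}-H_n\Big)+R^de^{-2M}.
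\]

\emph{Step 3: summation.} Distinct bonds leaving the cube $\La_n$ have distinct outer ends. By supermodularity, $\sum_b(H_{\La_n\cup b}-H_n)\le H_{n+1}-H_n$, where $b$ runs over the bonds meeting $\La_n$. This telescopes in $n$, so
\[
\sum_{\text{boundary}}Y_{b,n}\le C\frac{M^4}{r^2}\big(\cD_{n_{k+1}}+H_{n_{k+1}}\big)+R^Ce^{-2M}.
\]
By \eqref{eq:pair} and Young's inequality, the boundary pairs contribute at most $\frac1{32}\cD_{n_{k+1}}+C\sum Y_{b,n}$. We apply \eqref{eq:cost} on $[s,t]$ for every $t\le s'$, and use $s'-s\le r^2/M^5$:
\[
Z_k\le2H_{\La_r}(\mu_s|\rho)+8\,\cC(A)+\Big(\frac14+\frac{CM^4}{r^2}+\frac CM\Big)Z_{k+1}+R^Ce^{-2M}.
\]
For large $R$ this gives \eqref{eq:rec}. \qed

\subsection{Macroscopic stability -- (H2)}

These facts are classical. The Gaussian bound is due to Aronson \cite{Aro67} and the H\"older bound to Nash \cite{Nas58}. The $L^{p_0}$ bound is the parabolic Meyers estimate \cite{GS82} combined with Caccioppoli's inequality. The higher derivatives are given by the interior Schauder estimates \cite{LSU68}. Only the last of these uses the regularity of $\sD$.

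\subsection{Consistency estimate -- (H3)}

Let $\cB:=\{\{x,x+e_i\}:x\in\Box,\ 1\le i\le d\}$, and let $\Box^-$ be the set of sites of $\Box$ with no neighbour outside $\Box$. For $p\in\R^d$ let $\sx_p:=\sum_{x\in\La_\ell}(p\cdot x)\eta_x$. For $0<\rho<1$ write $\chi:=\chi(\rho)$ and
\[
\cE(u,v):=\ell^{-d}\sum_{b\in\cB}\nu_\rho(c_b\nabla_bu\,\nabla_bv),\qquad\cE(v):=\cE(v,v).
\]
Let $\cE_0$ be the same form with $c_b\equiv1$. Define symmetric matrices $\bar D,\bar D_*$ by
\[
2\chi\,p\cdot\bar Dp=\min_{\phi\text{ depending on }\Box^-}\cE(\sx_p+\phi),\qquad
2\chi\,q\cdot\bar D_*^{-1}q=\sup_{v\text{ local}}\big(2\cE_0(\sx_q,v)-\cE(v)\big).
\]
Since $\cE_0\le\cE\le\bar c\,\cE_0$ and $\cE_0(\sx_q)=2\chi|q|^2$, we have $I\le\bar D_*\le\bar cI$. The matrices $2\chi\bar D$ and $2\chi\bar D_*$ are the finite-volume conductivities $\bar{\mathbf c}(\rho,\Box)$ and $\bar{\mathbf c}_*(\rho,\Box)$ of \cite{FGW24}. We use the following estimate of their difference.

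\begin{theorem}[Funaki, Gu and Wang {\cite[Sections~4 and~5]{FGW24}}]\label{thm:fgw}
Under \textbf{(HSC)} there are $\gamma_0\in(0,1]$ and $C$ such that $\chi(\rho)\,|\bar D-\bar D_*|\le C\ell^{-\gamma_0}$ for every $\rho\in(0,1)$ and every power $\ell$ of $3$.
\end{theorem}

For each $i$ we construct a centred function $\phi_i$ and functions $J_{i,b}$, $b\in\cB$. They depend on $\La_\ell$, are bounded by $\ell^C$, and $J_{i,b}$ changes sign under $\eta\mapsto\eta^b$. With $q:=\sD^\rho e_i$, they satisfy
\begin{equation}\label{eq:fd}
\sum_{b\in\cB}c_b\nabla_b\sx_{e_i}+\cL\phi_i=\sum_{b\in\cB}\nabla_b\sx_q+\sum_{b\in\cB}J_{i,b}.
\end{equation}
For $b=\{x,y\}$ we can write $J_{i,b}=(\eta_x-\eta_y)\tilde J_{i,b}$, with $\tilde J_{i,b}$ independent of $\eta_x,\eta_y$. We also require
\begin{equation}\label{eq:small}
\ell^{-d}\sum_{b\in\cB}\nu_\rho(\tilde J_{i,b}^2)\le C\ell^{-\gamma_0/2}.
\end{equation}
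Given these, set
\[
\varphi_i^\rho:=\ell^{-d}\phi_i,\qquad w^\rho_i:=\ell^{-d}\sum_bJ_{i,b},\qquad\omega^\rho:=\ell^{-d}\sum_{i,b}J_{i,b}^2.
\]
The identity in \textbf{(H3)} is \eqref{eq:fd} divided by $\ell^d$. The bound on $\mu(w^\rho)$ follows from \eqref{eq:anti}. Finally $\nu_u(J_{i,b}^2)=2\chi(u)\nu_u(\tilde J_{i,b}^2)$, and $u\mapsto\nu_u(\tilde J_{i,b}^2)$ is $\ell^C$-Lipschitz. So \eqref{eq:small} gives the bound on $\nu_u(\omega^\rho)$, with $\gamma:=\gamma_0/3$.

\emph{Case $\chi(\rho)\le\ell^{-\gamma_0/2}$.} Let $c^0_b$ be the value of $c_b$ on the empty configuration if $\rho\le1/2$, and on the full one otherwise. Take
\[
\phi_i:=0,\qquad\sD^\rho:=\operatorname{diag}\big(c^0_{\{0,e_i\}}\big),\qquad J_{i,b}:=(c_b-c_b^0)\nabla_b\sx_{e_i}.
\]
Then \eqref{eq:fd} holds, and \eqref{eq:small} follows from $\nu_\rho(c_b\ne c_b^0)\le C\chi(\rho)$.

\emph{Case $\chi(\rho)>\ell^{-\gamma_0/2}$.} Take $\sD^\rho:=\bar D_*$. Let $\phi_i$ be the centred minimiser for $p=e_i$. Let $u_i$ solve
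\begin{equation}\label{eq:poisson}
\sum_{b\in\cB}c_b\nabla_bu_i=\sum_{b\in\cB}\nabla_b\sx_q,
\end{equation}
with mean zero on each communicating class of the exchanges along $\cB$. This is possible because the right-hand side has mean zero on each class, and $u_i$ depends only on $\La_\ell$. Then $\cE(u_i,v)=\cE_0(\sx_q,v)$ for every local $v$, so $u_i$ attains the supremum above. The functions
\[
J_{i,b}:=c_b\nabla_b(\sx_{e_i}+\phi_i-u_i)
\]
satisfy \eqref{eq:fd}. The right-hand side of \eqref{eq:poisson} telescopes to a centred function of the sites outside $\Box^-$, so $\cE_0(\sx_q,\phi_i)=0$. Therefore
\[
\cE(\sx_{e_i}+\phi_i-u_i)=2\chi\big(e_i\cdot\bar De_i-2e_i\cdot q+q\cdot\bar D_*^{-1}q\big)=2\chi\,e_i\cdot(\bar D-\bar D_*)e_i\le C\ell^{-\gamma_0},
\]
by Theorem~\ref{thm:fgw}. Dividing by $\chi$ gives \eqref{eq:small}.

It remains to bound $u_i$ and $\phi_i$. Consider a finite reversible chain with spectral gap $g$ and smallest stationary probability $\pi_*$. On centred functions, its semigroup has $L^\infty$ operator norm at most $\min(1,\pi_*^{-1/2}e^{-gt})$. So the centred solution of a Poisson equation is bounded by $g^{-1}(1+\log(1/\pi_*))$ times the supremum of the source.

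For $u_i$, the chain is an exclusion process on a connected graph with at most $C\ell^d$ vertices. Its gap is at least $\ell^{-C}$, by comparison with the Bernoulli--Laplace model \cite{DS93}, and $\pi_*\ge2^{-C\ell^d}$.

For $\phi_i$, let $\Pi$ be the conditional expectation given $\Box^-$. The Euler--Lagrange equation reads $\Pi\cL\phi_i=-\Pi\sum_{b\in\cB}c_b\nabla_b\sx_{e_i}$. The operator $\Pi\cL$ generates a chain on $\{0,1\}^{\Box^-}$ which is reversible for $\nu_\rho$, with Dirichlet form $\frac12\ell^d\cE$ and $\pi_*\ge\chi^{\ell^d}$. Exchanging a site of $\Box^-$ with a site of $\Box\setminus\Box^-$ on the same line resamples it, and takes at most $2\ell$ exchanges along $\cB$. By the Efron--Stein inequality, the gap is again at least $\ell^{-C}$. Thus $|u_i|+|\phi_i|\le\ell^C$. \qed

\section{Proof of the applications}

\begin{proof}[Proof of Theorem~\ref{thm:liouville}]
The restriction of the process to any box is a local solution. Theorem~\ref{thm:main} with $t_*=t$, $R=\sqrt t$ and small $\beta$ gives (ii). By (ii), a stationary measure is a weak limit of mixtures of Bernoulli measures. These mixtures form a weakly compact set, and they are stationary. This proves (i).

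For (iii), take $t_*=t$ and choose $R$ with $T(R/2)=t$. In the proof of Proposition~\ref{prop:nonlinear} we then have $s=0$, and $m_0=\eta^\ell$ whatever the conditioning. Since $\ell\ll\sqrt t\ll R$, the hypothesis shows that $\tilde m_0(\sqrt t\,\cdot)\to\rho$ weakly-$*$ in $L^\infty(\R^d)$. By the Gaussian and H\"older bounds of \textbf{(H2)}, the probability densities $t^{d/2}\psi^B_0(\sqrt t\,\cdot)$ lie in a fixed compact subset of $L^1(\R^d)$. So the integral in \eqref{eq:rep} tends to $\rho$, uniformly over the cells and the events. Hence $\rho_1$ and $\rho_J$ tend to $\rho$ uniformly over the $A_i$, and $\varrho\to\rho$ in probability. The first bound in \eqref{eq:main} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Apply Theorem~\ref{thm:main} around $x$, with $R:=N\min(\sqrt{t_1},1/4)$ and $t_*:=N^2t$. This gives (i).

For (ii), smooth the normalised indicator of $(x+\La_{n_*})/N$ over a layer of relative width $N^{-\beta}$. The resulting test function has $H^k$ norm $O(N^{C'\beta})$, where $C'$ depends on $d$ and $k$. Hence
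\[
\int\big|\bar\eta_{x+\La_{n_*}}-f_t(x/N)\big|\dd\mu_t^N=O\big(N^{-\beta}+N^{C'\beta-\kappa}\big).
\]
For small $\beta$, \eqref{eq:main} then gives $\EE|\varrho-f_t(x/N)|=O(N^{-\beta/a_0})$. On a box $\La$ we have $\|\nu_u-\nu_v\|_\TV\le|\La|\,|u-v|$, and (ii) follows for small $\alpha$.
\end{proof}

\begin{thebibliography}{DMOW18}
\small
\bibitem[AD24]{AD24} S. Armstrong and P. Dario. Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models. \emph{Electron. J. Probab.} 29, 2024.
\bibitem[AL87]{AL87} M. Avellaneda and F.-H. Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40, 1987.
\bibitem[Aro67]{Aro67} D. G. Aronson. Bounds for the fundamental solution of a parabolic equation. \emph{Bull. Amer. Math. Soc.} 73, 1967.
\bibitem[AS16]{AS16} S. Armstrong and C. Smart. Quantitative stochastic homogenization of convex integral functionals. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49, 2016.
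\bibitem[DMOW18]{DMOW18} D. Dizdar, G. Menz, F. Otto and T. Wu. The quantitative hydrodynamic limit of the Kawasaki dynamics. Preprint, 2018.
\bibitem[DS93]{DS93} P. Diaconis and L. Saloff-Coste. Comparison theorems for reversible Markov chains. \emph{Ann. Appl. Probab.} 3, 1993.
\bibitem[FGW24]{FGW24} T. Funaki, C. Gu and H. Wang. Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process. arXiv:2404.12234.
\bibitem[Fri90]{Fri90} J. Fritz. On the diffusive nature of entropy flow in infinite systems. \emph{Comm. Math. Phys.} 133, 1990.
\bibitem[FUY96]{FUY96} T. Funaki, K. Uchiyama and H.-T. Yau. Hydrodynamic limit for lattice gas reversible under Bernoulli measures. \emph{IMA Vol. Math. Appl.} 77, 1996.
\bibitem[Geo79]{Geo79} H.-O. Georgii. \emph{Canonical Gibbs measures}. Lecture Notes in Math. 760, Springer, 1979.
\bibitem[GGM22]{GGM22} A. Giunti, C. Gu and J.-C. Mourrat. Quantitative homogenization of interacting particle systems. \emph{Ann. Probab.} 50, 2022.
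\bibitem[GOVW09]{GOVW09} N. Grunewald, F. Otto, C. Villani and M. Westdickenberg. A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 45, 2009.
\bibitem[GPV88]{GPV88} M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. \emph{Comm. Math. Phys.} 118, 1988.
\bibitem[GS82]{GS82} M. Giaquinta and M. Struwe. On the partial regularity of weak solutions of nonlinear parabolic systems. \emph{Math. Z.} 179, 1982.
\bibitem[HS77]{HS77} R. Holley and D. Stroock. In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state. \emph{Comm. Math. Phys.} 55, 1977.
\bibitem[JLQY99]{JLQY99} E. Janvresse, C. Landim, J. Quastel and H.-T. Yau. Relaxation to equilibrium of conservative dynamics I: zero-range processes. \emph{Ann. Probab.} 27, 1999.
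\bibitem[JM18]{JM18} M. Jara and O. Menezes. Non-equilibrium fluctuations of interacting particle systems. arXiv:1810.09526.
\bibitem[KL99]{KL99} C. Kipnis and C. Landim. \emph{Scaling limits of interacting particle systems}. Springer, 1999.
\bibitem[Lan93]{Lan93} C. Landim. Conservation of local equilibrium for attractive particle systems on $\Z^d$. \emph{Ann. Probab.} 21, 1993.
\bibitem[Lig85]{Lig85} T. M. Liggett. \emph{Interacting particle systems}. Springer, 1985.
\bibitem[LS26]{LS26} C. Landim and S. Sethuraman. Non-equilibrium fluctuations of gradient exclusion processes in dimension $d\le3$. arXiv:2609.37897.
\bibitem[LSU68]{LSU68} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva. \emph{Linear and quasilinear equations of parabolic type}. Amer. Math. Soc., 1968.
\bibitem[MM22]{MM22} A. Menegaki and C. Mouhot. A consistence-stability approach to hydrodynamic limit of interacting particle systems on lattices. arXiv:2212.00079.
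\bibitem[MMM24]{MMM24} D. Marahrens, A. Menegaki and C. Mouhot. A consistency-stability approach to scaling limits of zero-range processes. arXiv:2412.16714.
\bibitem[Nas58]{Nas58} J. Nash. Continuity of solutions of parabolic and elliptic equations. \emph{Amer. J. Math.} 80, 1958.
\bibitem[Spi70]{Spi70} F. Spitzer. Interaction of Markov processes. \emph{Adv. Math.} 5, 1970.
\bibitem[Ste70]{Ste70} E. M. Stein. \emph{Topics in harmonic analysis related to the Littlewood--Paley theory}. Princeton Univ. Press, 1970.
\bibitem[Var93]{Var93} S. R. S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions II. \emph{Pitman Res. Notes Math. Ser.} 283, 1993.
\bibitem[Yau91]{Yau91} H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg--Landau models. \emph{Lett. Math. Phys.} 22, 1991.
\bibitem[Yau97]{Yau97} H.-T. Yau. Logarithmic Sobolev inequality for generalized simple exclusion processes. \emph{Probab. Theory Related Fields} 109, 1997.
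\end{thebibliography}

\end{document}
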